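\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,array}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\GL}{\mathsf{GL}}
\newcommand{\PB}{\mathsf{PB}}
\newcommand{\QA}{\mathsf{QA}}
\newcommand{\QDef}{\mathsf{QDef}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sE}{\mathsf{E}}
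\newcommand{\sC}{\mathsf{C}}
\newcommand{\sQ}{\mathsf{Q}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\spn}[1]{\langle #1\rangle}

\begin{document}

\title{Quantum deformations of affine four-space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the flat graded deformations of the polynomial ring in four variables, with no Calabi--Yau hypothesis. Exactly sixteen irreducible components of the space of quadratic algebras pass through the polynomial ring, and we construct a dense family of algebras in each. Six of the components arise by twisting the generic members of Pym's Calabi--Yau families. The other ten lie over special members with extra symmetry. The main step is a classification of the components of the variety of all quadratic Poisson brackets in four variables, carried out without computer calculations.
\end{abstract}

\tableofcontents

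\section{Introduction}

A graded deformation of $\CC[x_0,x_1,x_2,x_3]$ is given by six quadratic relations close to the commutators, chosen so that the algebra does not become smaller. This paper determines the irreducible components of the space of all such deformations.

Pym \cite{Py} solved the problem for the deformations that are Calabi--Yau. He found six families, corresponding to the six components of the space of degree-two foliations of $\PP^3$ \cite{CLN,LPT}. Every small deformation is a Zhang twist of a Calabi--Yau one by an automorphism, but this does not settle the general problem. The automorphism group jumps on special loci, and the twists of the algebras in such a locus can fill out a new component.

More recent work has approached the question through Artin--Schelter regular algebras of dimension four. Bhatoy, Ingalls, LaRoche and Nookala \cite{BILN} showed that 45 known families are dense in components of the moduli stack. Ingalls \cite{In} divided the possible eigenvalues of the Nakayama automorphism into 136 strata, and classified the Koszul regular domains over 114 of them by computer algebra. His classification is complete when the eigenvalues are distinct, and it is not confined to algebras near the commutative one. The strata that it leaves open include the one containing the polynomial ring and all unipotent twists of Calabi--Yau algebras. Our main result treats the deformations of the polynomial ring with no condition on eigenvalues.

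\begin{theorem}\label{thm:main}
Let $\QA$ be the variety of quadratic algebras $A$ with generators $x_0,\dots,x_3$, six relations and $\dim A_3\ge20$. Exactly sixteen irreducible components of $\QA$ contain the polynomial ring, and each of them is analytically irreducible at that point. They are the Zariski closures of the $\GL(4,\CC)$-orbits of the families in Section~\ref{sec:families}, and their dimensions are given in Table~\ref{tab}.
\end{theorem}

Following \cite{Py}, we use Kontsevich's quantization theorem to pass to the semiclassical limit, where the statement to be proved is the following.

\begin{theorem}\label{thm:poisson}
The variety of quadratic Poisson brackets in four variables has exactly sixteen irreducible components. They are the closures of the $\GL(4,\CC)$-orbits of the normal forms in Table~\ref{tab}.
\end{theorem}

The table describes a bracket by a one-form $\alpha$ and a traceless linear vector field $Z$, as in \eqref{eq:bracket} below. A tuple $(s_0,\dots,s_3)$ stands for $\sum s_ix_i\partial_i$, and angle brackets denote linear spans. With $E=\sum x_i\partial_i$ and $\vol=dx_0\wedge\dots\wedge dx_3$, we put
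\begin{gather*}
\omega(f,g)=(\deg f)f\,dg-(\deg g)g\,df,\qquad \theta=\omega(x_0,x_1),\qquad \beta(X,Y)=i_Ei_Xi_Y\vol,\\
\tau(a)=x_0x_1x_2x_3\sum a_i\frac{dx_i}{x_i}\quad\text{where }\sum a_i=0,\\
X_0=\sum\left(i-\tfrac54\right)x_i\partial_i,\qquad Y_0=x_0\partial_1+x_1\partial_2+x_2\partial_3 .
\end{gather*}

\begin{table}[t]
\centering\small\setlength{\extrarowheight}{2pt}
\caption{The sixteen components. In the three rows that involve $\theta$ we require $a_2=a_3$.}\label{tab}
\begin{tabular}{c|l|c|c}
Type & $\alpha$ & $Z$ & Dimension\\ \hline\hline
$\sL(1,1,1,1)$ & $\tau(a)$ & diagonal & $15+3$\\
$\sL(1,1,2)$ & $\tau(a)+r\theta$, \ $r\in\Sym^2\spn{x_0,x_1}$ & $(0,0,t,-t)$ & $11+7$\\
$\sR(2,2)$ & $\omega(Q_1,Q_2)$, \ $Q_1,Q_2$ quadrics & $0$ & $0+17$\\
$\sR(1,3)$ & $\omega(x_0,C)$, \ $C$ a cubic & $0$ & $0+22$\\
$\sS(2,3)$ & any form in $x_1,x_2,x_3$ alone & $tx_1\partial_0$ & $6+15$\\
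$\sE(3)$ & $s\beta(X_0,Y_0)$ & $tY_0$ & $12+3$\\ \hline
$\sL_1$ & $\tau(a)+r\theta$, \ $r\in\spn{x_0x_1}$ & $(s,-s,t,-t)$ & $14+3$\\
$\sL_2$ & $\tau(a)+r\theta$, \ $r\in\spn{x_0^2}$ & $(s,-3s,s+t,s-t)$ & $14+3$\\
$\sQ$ & $\omega(a_1x_0x_2+b_1x_1^2,\ a_2x_1x_3+b_2x_2^2)$ & $t(3,1,-1,-3)$ & $13+3$\\
$\sC_1$ & $\omega(x_0,C)$, \ $C\in\Sym^3\spn{x_1,x_2,x_3}$ & $t(3,-1,-1,-1)$ & $7+10$\\
$\sC_2$ & $\omega(x_0,C)$, \ $C\in\spn{x_0,x_1}\otimes\Sym^2\spn{x_2,x_3}$ & $t(1,1,-1,-1)$ & $9+7$\\
$\sC_3$ & $\omega(x_0,C)$, \ $C\in x_3\Sym^2\spn{x_1,x_2}+x_0^2\spn{x_1,x_2}$ & $t(1,-3,-3,5)$ & $11+5$\\
$\sC_4$ & $\omega(x_0,C)$, \ $C\in\spn{x_1x_2x_3,\,x_1^3,\,x_0x_2^2}$ & $t(3,-1,-3,1)$ & $13+3$\\
$\sC_5$ & $\omega(x_0,C)$, \ $C\in\spn{x_1x_2x_3,\,x_0x_1^2,\,x_0^2x_2}$ & $t(1,-1,-3,3)$ & $13+3$\\
$\sC_6$ & $\omega(x_0,C)$, \ $C\in\spn{x_1x_2x_3,\,x_1^3,\,x_0^2x_2}$ & $t(3,-1,-9,7)$ & $13+3$\\
$\sC_7$ & $\omega(x_0,C)$, \ $C\in\spn{x_0^2x_1,\,x_3(x_1^2-2x_0x_2),\,x_3^3}$ & $t(x_0\partial_1+x_1\partial_2)$ & $10+6$
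\end{tabular}
\end{table}

The Calabi--Yau problem is the slice $Z=0$, and setting $Z=0$ in the first six rows returns Pym's families. Thus only $\sR(2,2)$ and $\sR(1,3)$ remain components without being enlarged. The last ten rows cannot be reached by twisting generic Calabi--Yau algebras.

The seven rows in which $Z$ has distinct eigenvalues fall within the range of \cite{In}, and many of the individual algebras are familiar. Our contribution is the complete list of components, for which the repeated eigenvalues and Jordan blocks of $Z$ are the main difficulty. They account for the least expected entry, $\sC_7$: its general bracket is generically symplectic, yet $Z$ stays nilpotent under every small deformation. We have not matched our rows with the tables of \cite{In}. That paper also refers to companion work on the components through skew polynomial rings, which we have not seen.

Sorting quadratic brackets by the Jordan form of $Z$ goes back to Dufour and Haraki \cite{DH} and Liu and Xu \cite{LX}. They treated three variables, and \cite{DH} also treats nonresonant $Z$ in any dimension. Klinker \cite{Kl} set up the equations in four variables and computed examples. For an odd number of variables, Matviichuk, Pym and Schedler \cite{MPS} have constructed many components by deforming skew polynomial rings.

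\medskip
\emph{Outline:} Section~\ref{sec:reduction} states the results that we quote and proves two lemmas on one-forms with a symmetry. Section~\ref{sec:families} constructs the sixteen families of algebras. Section~\ref{sec:complete} shows that their limits exhaust the quadratic Poisson brackets. Section~\ref{sec:separate} shows that no family is redundant and completes the proofs of both theorems.

\section{Reduction to one-forms with a symmetry}\label{sec:reduction}

\subsection{Quadratic algebras and their limits}

All varieties are complex and reduced. Let $V=\spn{x_0,\dots,x_3}$, and write $\hat f$ for the symmetric tensor that represents a homogeneous polynomial $f$. A quadratic bivector is a linear map $\pi:\Lambda^2V\to\Sym^2V$. It defines a space of relations
\[
R_\pi=\spn{x\otimes y-y\otimes x-\widehat{\pi(x,y)}\ :\ x,y\in V}.
\]
The map $\pi\mapsto R_\pi$ is a $\GL(V)$-equivariant affine chart on $\mathsf{Gr}(6,V\otimes V)$, centred at the polynomial ring. Let $\QDef$ be the analytic germ of $\QA$ at the origin of this chart. By the Koszul deformation principle \cite{Dr}, it parametrizes the germs of flat graded deformations. Let $\PB$ be the cone of quadratic Poisson bivectors.

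\begin{theorem}[{\cite[Proposition 6]{Ko}, in the analytic form of \cite[\S2.1]{Py}}]\label{thm:kont}
The tangent cone of $\QDef$ is $\PB$, and this identification extends to an isomorphism of analytic germs $(\PB,0)\cong\QDef$.
\end{theorem}

If $g\in\GL(V)$ preserves a space of relations $R$, the \emph{Zhang twist} by $g$ has relations $(1\otimes g^{-1})R$ and the same Hilbert series \cite{Zh}. The twisted product of generators is $x\,g(y)$. Hence twisting a family by $e^{\hbar Z}$ adds $xZ(y)-Z(x)y$ to its semiclassical limit $\{x,y\}$.

\subsection{Brackets as pairs}

We identify $\mathfrak{gl}(V)$ with the linear vector fields and put $\g=\mathfrak{sl}(V)$. The rank and eigenvalues of a linear vector field are those of its action on $V$. Let $W$ be the space of one-forms $\alpha$ with cubic coefficients and $i_E\alpha=0$. Such a form satisfies $i_Ed\alpha=4\alpha$. It is \emph{integrable} if $\alpha\wedge d\alpha=0$.

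\begin{proposition}[\cite{Bo,LX}; see also \cite{Kl,Py}]
Every quadratic bivector is given by
\begin{equation}\label{eq:bracket}
\{f,g\}=\frac{df\wedge dg\wedge d\alpha}{4\,\vol}+E(f)Z(g)-Z(f)E(g)
\end{equation}
for a unique pair $(\alpha,Z)\in W\times\g$. It is Poisson if and only if $\alpha$ is integrable and $L_Z\alpha=0$.
\end{proposition}

The field $Z$ is a multiple of the modular vector field. The Pfaffian of a Poisson bracket \eqref{eq:bracket} is a fixed nonzero multiple of $i_Zi_Ed\alpha=4\,i_Z\alpha$. The case $Z=0$ is known.

\begin{theorem}[{\cite{CLN,LPT}; see \cite[\S3]{Py}}]\label{thm:cln}
The integrable forms in $W$ make up six irreducible components. Up to a change of basis, their general members are as follows: the forms $\tau(a)$; the forms $\ell mQ\,\eta$, where $\eta$ is logarithmic with poles on two planes $\ell,m$ and a quadric $Q$; the forms $\omega(Q_1,Q_2)$ for two quadrics; the forms $\omega(x_0,C)$ for a cubic; the forms in three variables; and the multiples of $\beta(X_0,Y_0)$.
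\end{theorem}

We shall use two identities, valid for $X\in\mathfrak{gl}(V)$, $Z\in\g$ and any polynomial $f$:
\begin{align}
d(i_Xi_Z\vol)&=i_{[X,Z]+\tr(X)Z}\vol,\label{eq:div}\\
df\wedge\beta(X,Z)&=E(f)\,i_Xi_Z\vol-X(f)\,i_Ei_Z\vol+Z(f)\,i_Ei_X\vol.\label{eq:wedge}
\end{align}
The first follows from Cartan's formula, and the second from contracting $df\wedge\vol=0$. When \eqref{eq:div} vanishes, we have $d\beta(X,Z)=4\,i_Xi_Z\vol$, and the pair $(\beta(X,Z),0)$ is the bivector $\pm X\wedge Z$.

\subsection{Integrating factors and basic forms}

If a linear vector field kills a nonzero polynomial, then the irreducible factors of that polynomial are eigenvectors. We use this fact without comment. The next lemma is classical.

\begin{lemma}\label{lem:factor}
Let $(\alpha,Z)\in\PB$ and suppose that $P=i_Z\alpha\neq0$. Then $Z(P)=0$ and $\alpha/P$ is closed. If $P=\prod f_i^{n_i}$ is the factorization into irreducibles and $D=\prod f_i^{n_i-1}$, then
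\begin{equation}\label{eq:closed}
\frac{\alpha}{P}=\sum\lambda_i\frac{df_i}{f_i}+d\Big(\frac hD\Big),\qquad \sum\lambda_i\deg f_i=0,
\end{equation}
for constants $\lambda_i$ and a homogeneous polynomial $h$ of the same degree as $D$.
\end{lemma}

\begin{proof}
We have $i_Zd\alpha=-dP$. Hence $Z(P)=0$ and $0=i_Z(\alpha\wedge d\alpha)=P\,d\alpha-dP\wedge\alpha$. Formula \eqref{eq:closed} is the standard expression for a closed rational one-form on projective space with poles bounded by $P$; see \cite{CM}.
\end{proof}

For $0\ne Z\in\g$, call $\alpha\in W$ \emph{basic for $Z$} if $i_Z\alpha=0$ and $L_Z\alpha=0$. A basic form is integrable, because the three-form $\alpha\wedge d\alpha$ is killed by both $i_E$ and $i_Z$.

For linear forms $\ell,m$ and a quadric $Q$, define $J=J(\ell,m,Q)\in\g$ by $i_J\vol=d\ell\wedge dm\wedge dQ$. Suppose that $\ell,m$ are independent and $Q$ is nondegenerate modulo $(\ell,m)$. Then $Q=x_2x_3+q(\ell,m)$ in a suitable basis $\ell,m,x_2,x_3$, so $J$ is a multiple of the semisimple field $x_2\partial_2-x_3\partial_3$.

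\begin{lemma}\label{lem:basic}
Let $\alpha$ be basic for $Z$.
\begin{enumerate}
\item If $Z$ has rank one, then $\alpha$ involves only the three variables killed by $Z$.
\item If $Z$ has rank two, then $Z=J(\ell,m,Q)$ for some $\ell,m,Q$. For any such expression, the polynomials killed by $Z$ form the ring $\CC[\ell,m,Q]$, and
\[
\alpha=(r+cQ)\,\omega(\ell,m)+\omega(q,Q),\qquad q,r\in\Sym^2\spn{\ell,m},\quad c\in\CC .
\]
\item If $Z$ has rank at least three, then $\alpha=\beta(X,Z)$ for some $X\in\mathfrak{gl}(V)$ with $[X,Z]=-\tr(X)Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We may take $Z=x_1\partial_0$, and then $i_{\partial_0}\alpha=i_{\partial_0}d\alpha=0$.

(2) Choose a basis $\ell,m,y,n$ with $Z\ell=Zm=0$. Since $Z$ is traceless, $Z=Q_n\partial_y-Q_y\partial_n$ for a quadric $Q$. The partial derivatives $Q_y,Q_n$ are independent linear forms. So any polynomial one-form killed by $i_Z$ equals $g\,dQ+g_1d\ell+g_2dm$ with polynomial coefficients. If the form is $Z$-invariant, then so are $g,g_1,g_2$. Apply this to $df$ for a homogeneous invariant $f$: Euler's formula and induction on the degree give $f\in\CC[\ell,m,Q]$. Now apply it to $\alpha$. The equation $i_E\alpha=0$ forces $g\in\Sym^2\spn{\ell,m}$. The difference $\alpha-\omega(g/2,Q)$ involves only $d\ell$ and $dm$ and is killed by $i_E$, so it is an invariant quadric times $\omega(\ell,m)$.

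(3) We use the division argument of \cite{CLN,CLN2}. The coefficients of $Z$ generate an ideal of depth at least three, so the Koszul complex of $Z\wedge(-)$ is exact at bivectors. The equation $i_Zd\alpha=0$ therefore gives $d\alpha=4\,i_Xi_Z\vol$ with $X$ linear. Contract with $E$ and use \eqref{eq:div}.
\end{proof}

\section{The sixteen families}\label{sec:families}

Every form in Table~\ref{tab} is integrable, since it is either basic or a multiple of a closed logarithmic form. It is also preserved by the field $Z$ in its row. For diagonal $Z$ this is a count of weights, in the rows $\sS(2,3)$ and $\sE(3)$ the form is basic for $Z$, and in the row $\sC_7$ we have $Z(x_0)=0$ and $Z(C)\in\CC x_0^3$. So each row defines an irreducible closed cone in $\PB$, the closure of the orbit of its normal forms. We denote this cone by the name of the row, and abbreviate $\sL(1,1,1,1)$ to $\sT$.

In the last column of the table, the first summand is the dimension of the set of conjugates of the fields $Z$. The second is the dimension of the fibre over a general $Z$, which is found by applying the centralizer of $Z$ to the normal forms. This enlarges the set of normal forms in only five rows. In $\sR(1,3)$ and $\sC_2$, the linear form $x_0$ moves in a $\PP^3$ and a $\PP^1$ respectively. In $\sL(1,1,2)$, $\sE(3)$ and $\sC_7$, we obtain the vector spaces of dimensions $7$, $3$ and $6$ that appear in the proofs of Propositions~\ref{prop:ranktwo} and~\ref{prop:nilp}.\footnote{Our dimensions are affine, whereas those in \cite[Table 1]{Py} are projective. For the Calabi--Yau family $\sL(1,1,2)$, counting two planes, a quadric and a ratio of residues gives $3+3+9+1=16$, one less than the entry there.}

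For each row we now construct a holomorphic family in $\QA$, parametrized by a connected manifold. Its semiclassical limits include the general normal form of the row, up to a change of basis. The parameters are taken small where necessary.

\subsection{The toric component}

\paragraph{Poisson structure.} The normal forms in $\sT$ are exactly the bivectors invariant under the diagonal torus, namely $\{x_i,x_j\}=c_{ij}x_ix_j$.

\paragraph{Quantization.} We take the skew polynomial rings $x_ix_j=e^{c_{ij}}x_jx_i$.

\subsection{The components $\sL(1,1,2)$, $\sL_1$ and $\sL_2$}

\paragraph{Poisson structure.} Put $c_0=(a_1-a_2)/4$ and $c_1=(a_2-a_0)/4$. The bracket of $(\tau(a)+r\theta,0)$ is given, for $i=0,1$, by
\[
\{x_0,x_1\}=0,\quad\{x_i,x_2\}=c_ix_ix_2,\quad\{x_i,x_3\}=-c_ix_ix_3,\quad\{x_2,x_3\}=(c_0+c_1)x_2x_3+r .
\]

\paragraph{Quantization.} As in \cite{CGS,Py}, consider the relations
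\[
x_0x_1=x_1x_0,\quad x_ix_2=e^{c_i}x_2x_i,\quad x_ix_3=e^{-c_i}x_3x_i,\quad x_2x_3=e^{c_0+c_1}x_3x_2+r .
\]
The first five make $x_0$ and $x_1$ commute with each term of the sixth. Hence all overlaps resolve, and the ordered monomials form a basis. In each of the three rows, $r$ has the same $Z$-weight as $x_2x_3$. So $e^Z$ is an automorphism, and we take the Zhang twist by it.

\subsection{The components $\sR(2,2)$ and $\sQ$}

\paragraph{Poisson structure.} A general bracket in $\sR(2,2)$ has the Sklyanin form $\{x_0,x_i\}=2u_ix_jx_k$, $\{x_j,x_k\}=2vx_0x_i$, where $(i,j,k)$ runs over the cyclic permutations of $(1,2,3)$ and $\sum u_i=0$; see \cite[\S3.3]{Py}. For the row $\sQ$, put $\kappa=a_1a_2$, $a=-2a_2b_1$ and $b=-2a_1b_2$. The bracket of $(\alpha,0)$ is
\begin{gather*}
\{x_i,x_{i+1}\}=\kappa x_ix_{i+1}\quad(i=0,1,2),\qquad\{x_0,x_2\}=ax_1^2,\qquad\{x_1,x_3\}=bx_2^2,\\
\{x_0,x_3\}=-\kappa x_0x_3+4b_1b_2x_1x_2 .
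\end{gather*}

\paragraph{Quantization.} For $\sR(2,2)$ we take the Sklyanin algebras
\[
[x_0,x_i]=u_i(x_jx_k+x_kx_j),\qquad[x_j,x_k]=v(x_0x_i+x_ix_0),
\]
with parameters near the origin of the hypersurface $u_1+u_2+u_3+v^2u_1u_2u_3=0$. They lie in $\QA$ for general parameters by \cite{SS}, and hence for all parameters.

For $\sQ$, put $q=e^\kappa$ and $c=4b_1b_2\,\kappa\coth\kappa$, and impose
\begin{gather*}
x_ix_{i+1}=qx_{i+1}x_i\quad(i=0,1,2),\qquad x_0x_2=x_2x_0+ax_1^2,\qquad x_1x_3=x_3x_1+bx_2^2,\\
x_0x_3=q^{-1}x_3x_0+cx_2x_1 .
\end{gather*}
Read these as reduction rules, from left to right. The overlaps $x_0x_1x_2$ and $x_1x_2x_3$ resolve identically. The two reductions of $x_0x_1x_3$ differ by $\big((q^2-1)c-(q^2+1)ab\big)x_2x_1^2$, and those of $x_0x_2x_3$ differ by the same multiple of $x_2^2x_1$, up to sign. This coefficient vanishes by the choice of $c$, so the diamond lemma gives flatness. The relations are homogeneous for $Z$, and we twist by $e^Z$.

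\subsection{The components $\sR(1,3)$ and $\sC_1,\dots,\sC_7$}

\paragraph{Poisson structure.} For $\pi=(\omega(x_0,C),0)$, the element $x_0$ is central and $\{x_j,x_k\}=\partial_iC$, with $(i,j,k)$ cyclic.

\paragraph{Quantization.} Let $A(C)$ be the algebra with relations $R_\pi$; compare \cite{LSV,EG,Py}. It is the quotient of the free $\CC[x_0]$-algebra on $x_1,x_2,x_3$ by the three elements
\[
r_i=[x_j,x_k]-\widehat{\partial_iC}.
\]
The free algebra has dimension $40$ in degree three, where the ideal is spanned by the $21$ elements $x_0r_i$, $x_jr_i$, $r_ix_j$ with $1\le i,j\le3$. These satisfy $\sum[x_i,r_i]=0$, by the Jacobi identity and because $\sum_{i=0}^3x_i\otimes\widehat{\partial_iC}$ and $\sum_{i=0}^3\widehat{\partial_iC}\otimes x_i$ both equal $3\hat C$. Thus $\dim A(C)_3\geq20$. Since $R_\pi$ is equivariant in $\pi$, the map $e^Z$ is an automorphism, and we twist by it.

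\begin{example}
In the row $\sC_7$, the algebra $A(C)$ has $x_0$ central and
\begin{gather*}
[x_1,x_2]=b(x_1^2-2x_0x_2)+3cx_3^2,\qquad[x_3,x_1]=-2bx_0x_3,\\
[x_2,x_3]=ax_0^2+b(x_1x_3+x_3x_1).
\end{gather*}
It is twisted by the automorphism that fixes $x_0,x_3$ and sends $x_1\mapsto x_1+tx_0$ and $x_2\mapsto x_2+tx_1+\tfrac12t^2x_0$.
\end{example}

\subsection{The components $\sS(2,3)$ and $\sE(3)$}

\paragraph{Poisson structure.} In the row $\sS(2,3)$, the bracket of $(\alpha,0)$ vanishes on $\CC[x_1,x_2,x_3]$, and $\delta=\{x_0,-\}$ is a derivation of this ring. In the row $\sE(3)$, the bivectors are $Y_0\wedge(sX_0+tE)$, up to the signs of $s$ and $t$. Here $[Y_0,X_0]=Y_0$ and $\tr X_0=1$.

\paragraph{Quantization.} For $\sS(2,3)$ we twist the Ore extension $\CC[x_1,x_2,x_3][x_0;\delta]$ by the automorphism $x_0\mapsto x_0+tx_1$. For $\sE(3)$ we take the quadratic relations of the product
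\[
f\star g=\sum_{k\ge0}\frac1{k!}\,Y_0^k(f)\cdot\Big(\prod_{j=0}^{k-1}(sX_0+tE-js)\Big)(g)
\]
on the polynomial ring. For $s\neq0$ this is the associative product of \cite{CGG} for the derivations $Y_0$ and $X_0+(t/s)E$, and associativity at $s=0$ follows by continuity. For small $s,t$ the multiplication maps from $V^{\otimes2}$ and $V^{\otimes3}$ are surjective, so we obtain a point of $\QA$. These twists of Pym's exceptional algebra were studied by Lecoutre and Sierra \cite{LS}.

\section{Completeness of the list}\label{sec:complete}

Let $\cK\subset\PB$ be the union of the sixteen cones. We prove that $\cK=\PB$. Since $\cK$ is closed, it is enough to exhibit a given pair as a limit of points of $\cK$. In particular, we may always replace a pair by the general member of an irreducible family of Poisson pairs containing it.

\begin{lemma}\label{lem:toric}
Let $S,X,Y\in\g$ commute, with $S$ semisimple. Then every bivector in $\Lambda^2\spn{E,S,X,Y}$ lies in $\sT$.
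\end{lemma}

\begin{proof}
A pair of commuting matrices is a limit of simultaneously diagonalizable pairs \cite{MT}. Apply this to $X$ and $Y$ on each eigenspace of $S$.
\end{proof}

\subsection{Brackets with zero Pfaffian}

\begin{proposition}\label{prop:ranktwo}
If $(\alpha,Z)\in\PB$ and $i_Z\alpha=0$, then $(\alpha,Z)\in\cK$.
\end{proposition}

\begin{proof}
Suppose first that $Z\neq0$, and apply Lemma~\ref{lem:basic}. If $Z$ has rank one, the pair lies in $\sS(2,3)$.

If $Z$ has rank two, perturb $Q$ in the formulae for $Z$ and $\alpha$ so that $Z$ becomes $(0,0,t,-t)$ in some basis. The basic forms are now the seven-dimensional space of forms
\begin{equation}\label{eq:seven}
(r+cx_2x_3)\,\theta+\omega(q,x_2x_3),\qquad q,r\in\Sym^2\spn{x_0,x_1},\quad c\in\CC.
\end{equation}
A general $q$ becomes $x_0x_1$ after a change of basis, so the pair lies in $\sL(1,1,2)$.

If $Z$ has rank at least three and $\tr X=0$, then Lemma~\ref{lem:toric} applies with $S=0$. If $s=\tr X\ne0$, the relation $[X,Z]=-sZ$ forces $Z$ to be nilpotent, so we may take $Z=Y_0$. Then $X-sX_0$ is traceless and commutes with $Y_0$, so it lies in the span of the matrix powers $Y_0,Y_0^2,Y_0^3$. (Modulo $Y_0$, such $X$ span a three-dimensional space.) Since $[X_0,Y_0^k]=-kY_0^k$, conjugation by the exponential of a polynomial in $Y_0$ takes $X$ to $sX_0$. So the pair lies in $\sE(3)$.

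It follows that the first six rows dominate, in order, the six components of Theorem~\ref{thm:cln}. Each row is stable under rescaling $Z$, so the pairs with $Z=0$ also lie in $\cK$.
\end{proof}

\subsection{Brackets whose modular field is not nilpotent}

\begin{proposition}\label{prop:ss}
If $(\alpha,Z)\in\PB$ and $Z$ is not nilpotent, then $(\alpha,Z)\in\cK$.
\end{proposition}

Let $Z=S+N$ be the Jordan decomposition, so that $S\ne0$ and both $S$ and $N$ preserve $\alpha$. In this subsection, a \emph{weight} is an eigenvalue of $S$. We begin with an observation about a field $X\in\g$ that commutes with $S$:
\begin{equation}\label{eq:commute}
L_N\beta(X,S)=0\quad\Longrightarrow\quad[N,X]=0 .
\end{equation}
Indeed, $\beta(X,S)=0$ implies $X\wedge S=0$, and hence $X\in\CC S$ because $S$ has rank at least two. Since $L_N\beta(X,S)=\beta([N,X],S)$, the hypothesis gives $[N,X]=cS$. Taking traces on the eigenspaces of $S$ shows that $c=0$.

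\begin{definition}
A \emph{datum} for $S$ consists of a linear form $\ell$ of nonzero weight, a nonzero cubic $C$, and fields $X,Y\in\g$ such that $S,X,Y$ commute and all kill $\ell C$. Its \emph{associated pair} is
\[
\big(\omega(\ell,C)+\beta(X,S),\ S+Y\big).
\]
\end{definition}

By \eqref{eq:wedge}, the form $\beta(X,S)/\ell C$ is closed. So is $\omega(\ell,C)/\ell C$, and therefore the associated pair lies in $\PB$. Proposition~\ref{prop:ss} follows from the next three lemmas.

\begin{lemma}
The pair $(\alpha,S+N)$ lies in $\cK$ or is associated with a datum.
\end{lemma}

\begin{proof}
Put $P=i_S\alpha$.

\emph{Suppose that $P=0$.} If $S$ has rank at least three, then $\alpha=\beta(X,S)$ by Lemma~\ref{lem:basic}. As $S$ is not nilpotent, $X$ is traceless and commutes with $S$. By \eqref{eq:commute} and Lemma~\ref{lem:toric}, the pair lies in $\sT$.

If $S$ has rank two, then $S$ is a multiple of $(0,0,1,-1)$ and $\alpha$ has the form \eqref{eq:seven}. By Proposition~\ref{prop:ranktwo} we may assume $N\neq0$, say $N=x_0\partial_1$. Invariance under $N$ gives $r\in\CC x_0^2$ and $q=bx_0^2$. Put $x_1'=x_0+tx_1$. Replace $q$ by $bx_0x_1'$ and $N$ by $x_1'\partial_1-\frac t4E$. For $t\ne0$ the result is a normal form of type $\sL_2$ in the basis $x_0,x_1',x_2,x_3$, and it tends to our pair as $t\to0$.

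\emph{Suppose that $P\ne0$.} Apply Lemma~\ref{lem:factor} to $(\alpha,S)$. If every $f_i$ had weight zero, contracting \eqref{eq:closed} with $S$ would give $S(h)=D$ with $S(D)=0$. This is impossible because $S$ is semisimple. As $P$ has weight zero, at least two of the $f_i$ have nonzero weight.

Assume that none of these is linear. Then $P=Q_1Q_2$ with irreducible quadrics of weights $\pm2t\neq0$, and $\alpha$ is a multiple of $\omega(Q_1,Q_2)$. An eigenvector quadric of rank four has weight $\frac12\tr S=0$, so $Q_1$ has rank three. On the span of its variables $S$ has eigenvalues $t$ and $t\pm u$ for some $u$, so the fourth eigenvalue is $-3t$. In the same way $Q_2$ produces the eigenvalues $-t$ and $3t$. Thus $S=t(3,1,-1,-3)$ and $N=0$, and the pair lies in $\sQ$.

Otherwise $P=-4a\,\ell C$, where $\ell$ is linear of weight $a\ne0$. Since $i_S\omega(\ell,C)=P$, the form $\gamma=\alpha-\omega(\ell,C)$ is basic for $S$. Moreover, $\gamma/P$ is closed.

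We claim that $\gamma=\beta(X,S)$ for some $X\in\g$ commuting with $S$. If $S$ has rank at least three, this is Lemma~\ref{lem:basic}. If it has rank two, then $\ell$ is a multiple of $x_2$ or $x_3$, and $\gamma$ has the form \eqref{eq:seven}. The equation $P\,d\gamma=dP\wedge\gamma$ implies that $\ell$ divides $d\ell\wedge\gamma$, which means that $r=0$. The forms with $r=0$ make up a four-dimensional space. By \eqref{eq:wedge} it contains the forms $\beta(X,S)$, where $X$ runs over the five-dimensional centralizer of $S$ in $\g$. The map $X\mapsto\beta(X,S)$ has kernel $\CC S$, so the claim follows.

By \eqref{eq:wedge}, the closedness of $\gamma/P$ now says that $X(P)=0$. The field $N$ kills $P$, hence $\ell$ and $C$, and so it preserves $\gamma$. By \eqref{eq:commute}, the quadruple $(\ell,C,X,N)$ is a datum.
\end{proof}

\begin{lemma}\label{lem:diag}
If $X$ and $Y$ are semisimple, the pair associated with a datum lies in $\cK$.
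\end{lemma}

\begin{proof}
Diagonalize $\fa=\spn{S,X,Y}$ in a basis with $x_0=\ell$. Then $\beta(X,S)=\tau(a)$ for some $a$. The monomial $x_0^3$ cannot occur in $C$, while $x_1x_2x_3$ always can. Any other monomial can occur only if every $(s_0,\dots,s_3)\in\fa$ satisfies the relation below it, where $\{i,j,k\}=\{1,2,3\}$:
\[
\begin{array}{c|c|c|c|c}
x_i^2x_j & x_0x_jx_k & x_0x_i^2 & x_0^2x_i & x_i^3\\ \hline
s_i=s_k & s_i=s_0 & s_i=-s_0 & s_i=-3s_0 & s_i=-s_0/3
\end{array}
\]
These relations define fifteen distinct planes in the space of traceless diagonal matrices. We may assume that $C$ is a general combination of the permitted monomials.

\emph{Suppose that at most one relation holds on $\fa$.} If there is none, then $C$ is a multiple of $x_1x_2x_3$. If there is one from the first two columns, then $C=x_jq(x_i,x_k)$ or $C=x_jx_k(bx_i+cx_0)$, and $C$ becomes $x_1x_2x_3$ in another eigenbasis of $\fa$. In all these cases the pair lies in $\sT$.

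For the last three columns we may take $i=1$, and then
\begin{equation}\label{eq:binomial}
C=x_1(bx_2x_3+cr),\qquad r=x_0x_1,\ x_0^2\ \text{ or }\ x_1^2 .
\end{equation}
Here $\omega(x_0,x_1x_2x_3)=\tau(-3,1,1,1)$, and $\omega(x_0,x_1r)$ is a multiple of $r\theta$. If $\beta(X,S)\neq0$, then $X$ and $S$ span the plane defined by the relation. This plane contains $(0,0,1,-1)$, so $a_2=a_3$. The pair therefore lies in $\sL_1$ or $\sL_2$, after exchanging $x_0$ and $x_1$ when $r=x_1^2$.

\emph{Suppose that two relations hold.} Then $\fa=\CC S$ and $\beta(X,S)=0$. Normalize the weights so that $s_0=1$ and $s_1+s_2+s_3=-1$. Either two of $s_1,s_2,s_3$ lie in $\{1,-1,-3,-\frac13\}$, or two are equal and the third lies in this set. Up to order, this leaves nine triples. The six triples
\[
(-\tfrac13,-\tfrac13,-\tfrac13),\quad(1,-1,-1),\quad(-3,-3,5),\quad(-\tfrac13,-1,\tfrac13),\quad(-1,-3,3),\quad(-\tfrac13,-3,\tfrac73)
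\]
give $\sC_1,\dots,\sC_6$. The other three are $(-1,0,0)$, $(-3,1,1)$ and $(-\frac13,1,-\frac53)$. For these, $C$ is respectively
\[
x_1\big(q(x_2,x_3)+cx_0x_1\big),\qquad x_1\,q(x_0,x_2,x_3),\qquad x_1\big((bx_2+b'x_0)x_3+cx_1^2\big),
\]
with $q$ a general quadric. A change of eigenbasis fixing $x_0$ brings each of these to the form \eqref{eq:binomial}, so the pair lies in $\sL_1$ or $\sL_2$.
\end{proof}

\begin{lemma}
The pair associated with any datum lies in $\cK$.
\end{lemma}

\begin{proof}
Put $P=\ell C$. Let $\fa$ be the span of $S$ and the semisimple and nilpotent parts of $X$ and $Y$. It is abelian, kills $P$ and preserves the associated pair. By Lemma~\ref{lem:diag} we may assume that $\fa$ contains a nilpotent element $M\neq0$. In each case below, we either show that the pair lies in $\sT$ or deform the datum to one covered by Lemma~\ref{lem:diag}. The letters $x,y,z,w$ denote an eigenbasis of $S$.

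\emph{Case 1: $S$ is a multiple of $(1,1,1,-3)$ and $\fa\subset\spn{S,x\partial_y,z\partial_y}$.} Then $P=wf(x,z)$. After perturbing $C$ and changing the basis of $\spn{x,z}$, we have $P=wxz(x+z)$. Deform the last factor to $x+z+ty$. For $t\neq0$, the traceless fields
\[
tx\partial_x-(2x+z+ty)\partial_y,\qquad tz\partial_z-(x+2z+ty)\partial_y
\]
kill the deformed quartic and are diagonal in the basis formed by its four factors. At $t=0$ they span $\spn{x\partial_y,z\partial_y}$. Writing $X$ and $Y$ in terms of $S$ and these two fields gives the required deformation.

\emph{Case 2: $\dim\fa\geq3$.} For $k\le3$, an abelian subalgebra of $\mathfrak{gl}_k$ has dimension at most $k$. Those of dimension $k$ are the algebras of polynomials in a regular matrix and, for $k=3$, the conjugates of $\spn{1,x\partial_y,x\partial_z}$ and $\spn{1,x\partial_y,z\partial_y}$. So $\fa+\CC E$ is four-dimensional, and is a product of such algebras over the eigenspaces of $S$. If the last type occurs, we are in Case 1. Otherwise a basis of $\fa+\CC E$ is a commuting frame on a dense open set. An invariant bivector has constant coefficients in this frame, so Lemma~\ref{lem:toric} applies.

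\emph{Case 3: $\fa=\spn{S,M}$ and Case 1 does not hold.} We claim that, after perturbing $C$,
\begin{equation}\label{eq:jac}
P=\ell mQ,\qquad M=\kappa J(\ell,m,Q),
\end{equation}
for a constant $\kappa$ and eigenvectors $m,Q$ of $S$ of degrees one and two.

Suppose that $M$ has rank two. Up to scaling $S$, there are two possibilities:
\begin{align*}
S&=(1,1,-1,-1), & M&=x\partial_y+z\partial_w, & v&=xw-yz;\\
S&=(1,1,1,-3), & M&=x\partial_y+y\partial_z, & v&=y^2-2xz.
\end{align*}
By Lemma~\ref{lem:basic}, $P$ lies in $\CC[x,z,v]$ or $\CC[x,w,v]$ respectively, and $\ell$ is a multiple of one of the two linear generators. As $P$ has weight zero and is divisible by $\ell$, it equals $xz(bxz+cv)$ or $xw(bx^2+cv)$. We may take $c\neq0$, and then \eqref{eq:jac} holds.

Otherwise $M=x\partial_y$ has rank one. Let the weights of $x,y,z,w$ be $a,a,b,c$, so that $2a+b+c=0$. The quartic $P$ involves only $x,z,w$. It contains no fourth power of a variable, since that variable would have weight zero whereas $\ell$ divides $P$. A remaining monomial other than $x^2zw$ has weight zero only if
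\[
a=b,\quad a=c,\quad b=c,\quad a=0,\quad a=-3b\quad\text{or}\quad a=-3c,
\]
and no two of these equations hold together. The first two belong to Case 1. Up to exchanging $z$ and $w$, it follows that $P$ lies in $x^2\Sym^2\spn{z,w}$, in $zw\spn{x^2,zw}$ or in $xz\spn{xw,z^2}$. After perturbing $C$ and changing the eigenbasis, $P$ is one of
\[
x^2zw,\qquad zw(x^2+zw),\qquad xz(xw+z^2).
\]
In the last two cases, let $m$ be the other linear factor. In the first, choose $m$ so that $\{\ell,m\}$ is $\{x,z\}$ or $\{x,w\}$, up to scalars. Then $d\ell\wedge dm\wedge dQ$ is a nonzero multiple of $x\,dx\wedge dz\wedge dw$, which proves \eqref{eq:jac}.

Now extend $\ell,m$ to an eigenbasis $\ell,m,u,u'$ of $S$. The product $uu'$ has the same weight as $Q$. Replace $Q$ by $Q_t=Q+tuu'$ and $M$ by $\kappa J(\ell,m,Q_t)$. This field commutes with $S$ and kills $\ell mQ_t$. For general $t$ it is semisimple, because $Q_t$ is nondegenerate modulo $(\ell,m)$. Since $X,Y\in\spn{S,M}$, this gives the required deformation.
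\end{proof}

\subsection{Brackets whose modular field is nilpotent}

Given a nonzero nilpotent $N$, choose an $\mathfrak{sl}_2$-triple containing it, with $[H,N]=2N$, and put $N_t=N+tH$. For $t\ne0$ this element is conjugate to $tH$. Call an integer a \emph{common weight} of a finite-dimensional $\mathfrak{sl}_2$-module if it is an $H$-weight of every irreducible summand. Curves in such a module will be polynomial in $t$.

\begin{lemma}\label{lem:sl2}
Let $k$ be a common weight of a module.
\begin{enumerate}
\item Every vector killed by $N$ is the value at $t=0$ of a curve $v_t$ with $N_tv_t=ktv_t$.
\item Let $u_t$ be a curve with $N_tu_t=jtu_t$, and let $Nh=u_0$. Then there is a curve $v_t$ with $N_tv_t=ktv_t$ and $v_t=u_t+(k-j)th+O(t^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) It suffices to treat a highest weight vector $e_0$ in an irreducible module with weight basis $e_0,\dots,e_p$, where $Ne_i=e_{i-1}$. Take $v_t=\sum c_it^ie_i$, with $c_0=1$ and $c_{i+1}=(k-p+2i)c_i$. The only remaining condition is $c_{p+1}=0$, which holds because $k$ is a weight.

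(2) Take $v_t$ as in (1) with $v_0=u_0$, and write $v_t-u_t=th'+O(t^2)$. Applying $N_t$ gives $Nh'=(k-j)u_0$. Now add $t$ times a curve as in (1) through $(k-j)h-h'$.
\end{proof}

\begin{proposition}\label{prop:nilp}
Let $(\alpha,N)\in\PB$, with $N$ nilpotent and $P=i_N\alpha\neq0$. Then the pair lies in $\sC_7$ or is a limit of Poisson pairs whose vector field is not nilpotent.
\end{proposition}

\begin{proof}
For the second alternative, it suffices to find integrable forms $\alpha_t\to\alpha$ in $W$ and fields $Z_t\to N$ in $\mathfrak{gl}(V)$ such that
\[
L_{Z_t}\alpha_t=\tr(Z_t)\,\alpha_t
\]
and $Z_t$ has at least two distinct eigenvalues for $t\neq0$. The traceless part of $Z_t$ then preserves $\alpha_t$.

Write $\alpha/P=\eta+d(h/D)$ as in \eqref{eq:closed}, where $\eta$ is the logarithmic part. The field $N$ kills every $f_i$, so contracting with $N$ gives
\[
N(h)=D .
\]
In particular, $D$ is not constant. We first remove a degenerate case, and then argue according to $D$.

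\emph{Case 0: $h$ and the $f_i$ involve at most three variables.} The span of their variables is $N$-stable, because the span of $h$, $D$ and the $f_i$ is. Enlarge it to an $N$-stable subspace $U$ of dimension three. Every element of $W$ in the variables $U$ is integrable, and $N|_U\neq0$.

If $N|_U$ has rank two, take a triple for it in $\mathfrak{sl}(U)$. The forms in $W$ in the variables $U$ have even $H$-weights, so $0$ is a common weight. Lemma~\ref{lem:sl2}(1) provides $\alpha_t$. We take $Z_t=N+tH$, extending $H$ by zero on a complement of $U$.

Otherwise $U=\spn{x,y,z}$ and $N|_U=x\partial_y$. Then $P\in\CC[x,z]$ and $x\,\partial_yh=D$. Hence $P=x^2p$ for a quadric $p$, and $h/D-y/x$ depends only on $x$ and $z$. Every element of $W$ in the variables $x,z$ equals $\omega(x,f)$ for a cubic $f(x,z)$, so $\alpha=p\,\omega(x,y)+\omega(x,f)$. We take
\begin{equation}\label{eq:shift}
\alpha_t=p\,\omega(x,y)+\omega(x+ty,f),\qquad Z_t=N+ty\partial_y .
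\end{equation}
Both terms of $\alpha_t$ are eigenvectors of $Z_t$ with eigenvalue $t=\tr Z_t$.

From now on we assume that Case 0 does not hold.

\emph{Case 1: $D=\ell$ is linear.} Then $P=\ell^2Q$ with $Q$ squarefree, and $h=n$ is linear. For any curve of linear forms $\ell_t=\ell+tn+O(t^2)$, the forms
\[
\alpha_t=\ell\,\ell_tQ\,\big(\eta+t^{-1}d\log(\ell_t/\ell)\big)
\]
lie in $W$, are integrable and tend to $\alpha$.

If $Q$ has rank at most three, then $\ell$ and $Q$ together involve at most three variables. This is clear in rank two. In rank three, $N$ maps $V$ into the span of the variables of $Q$, and $\ell=Nn$. So these variables span an $N$-stable subspace $U$, with $V=U\oplus\CC n$. Take $\ell_t=\ell+tn$ and $Z_t=N+tn\partial_n$, where $\partial_n$ kills $U$. This field kills $\ell$ and the factors of $Q$, and multiplies $\ell_t$ by $t=\tr Z_t$.

If $Q$ has rank four, then $N$ is skew for the dual form on $V$. From $Nn=\ell$ and $N\ell=0$ we get $(\ell,n)=(\ell,\ell)=0$. Write $V=A\otimes B$ for symplectic planes $A$ and $B$, with
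\[
\ell=a\otimes b,\qquad n=a'\otimes b+a\otimes b'.
\]
The orthogonal Lie algebra is $\Sym^2A\oplus\Sym^2B$, where $a_1a_2$ acts on $A$ by $u\mapsto\frac12\big((a_1,u)a_2+(a_2,u)a_1\big)$, and similarly for $B$. Since $N$ is nilpotent and kills $\ell$, we have $N=\mu a^2+\nu b^2$. The equation $Nn=\ell$ reads $\mu(a,a')+\nu(b,b')=1$. Take
\[
\ell_t=(a+ta')\otimes(b+tb'),\qquad Z_t=\mu\,a(a+ta')+\nu\,b(b+tb').
\]
Then $Z_t$ is traceless and kills $Q$, and it has eigenvalues $-t/2$ on $\ell$ and $t/2$ on $\ell_t$.

\emph{Case 2: $D$ is an irreducible quadric.} Then $P=D^2$ and $\alpha=\frac12\omega(D,h)$. As $D$ lies in both the kernel and the image of $N$, it is a sum of monomials of positive $H$-weight. If $H$ is $(1,0,0,-1)$ or $(2,0,0,-2)$, all such monomials are divisible by $x_0$. If $H=(1,1,-1,-1)$, they involve only $x_0$ and $x_1$. So irreducibility forces $N$ to be regular. Then $\Sym^2V$ has highest weights $6$ and $2$, and $\pm2$ are common weights. Lemma~\ref{lem:sl2} gives eigenvectors $u_t=D+O(t)$ and $v_t=u_t+4th+O(t^2)$ of $N_t$, with eigenvalues $-2t$ and $2t$. Take $\alpha_t=\omega(u_t,v_t)/8t$ and $Z_t=N_t$.

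\emph{Case 3: $D$ is a reducible quadric.} Then $P=\ell mD$ and $D=\ell w$, where $\ell,m$ are independent and $w\in\{\ell,m\}$. Also $\eta=\lambda\,d\log(m/\ell)$. We claim that there is a basis $\ell,m,y,n$ in which
\[
h=wn+h'(\ell,m,y),\qquad\text{with $w$ and $\partial_yh'$ linearly independent.}
\]
Consider the rank of $h$ modulo $(\ell,m)$.
\begin{itemize}
\item If it is two, then $h=yn+q(\ell,m)$. So $D=N(h)$ lies in the ideal $(y,n)$, which is false.
\item If it is one, then $h=y^2+w'n+q(\ell,m)$ with $w'\in\spn{\ell,m}$. So $D$ lies in the ideal $(y,w')$, and $w'$ divides $D$. After rescaling $n$, and exchanging $\ell$ and $m$ if necessary when $D=\ell m$, we have $w'=w$.
\item If it is zero, then $h=wn+w'y$ with $\{w,w'\}=\{\ell,m\}$. The forms $\ell,m,y,n$ are independent because Case 0 is excluded.
\end{itemize}
This proves the claim. The field $N-\ell\partial_n$ kills $\ell$, $m$ and $h$, so it equals $\mu J(\ell,m,h)$ for a constant $\mu$.

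Let $k$ be the multiplicity of $\ell$ in $D$. Put $\ell_t=\ell-tn/k$, and let $D_t$ be obtained from $D$ by substituting $\ell_t$ for $\ell$. Put $Q_t=D+th'$ and $h_t=(Q_t-D_t)/t$, so that $h_t\to h$. Take
\[
\alpha_t=\ell_tmQ_t\Big(\lambda\,d\log\frac m{\ell_t}+\frac1t\,d\log\frac{Q_t}{D_t}\Big),\qquad Z_t=\ell_t\partial_n+\mu J(\ell_t,m,h_t).
\]
These tend to $\alpha$ and $N$. The field $Z_t$ kills $m$ and $Q_t$, and multiplies $\ell_t$ by $-t/k=\tr Z_t$.

\emph{Case 4: $D$ is a cubic.} Then $D=\ell^3$, $P=\ell^4$ and $\alpha=\omega(\ell,h)$. We go through the Jordan types of $N$.

In type $(2,1,1)$, the equation $N(h)=\ell^3$ lets us write $\ell=x$, $N=x\partial_y$ and $h=x^2y+f$, with $f$ independent of $y$. We use \eqref{eq:shift} with $p=x^2$. The form $\alpha_t$ is integrable because it equals $\omega(x+ty,\,f-x^3/3t)$.

In types $(2,2)$ and $(4)$, the form $\ell$ has $H$-weight $p=1$ and $p=3$ respectively. In the first type all weights of $\Sym^3V$ are odd, and in the second its highest weights are $9$, $5$ and $3$. In both, $-p$ is a common weight. Lemma~\ref{lem:sl2}(2), with $u_t=\ell^3$, gives an eigenvector $v_t=\ell^3-4pth+O(t^2)$ with eigenvalue $-pt$. Take $\alpha_t=-\omega(\ell,v_t)/4pt$ and $Z_t=N_t$.

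In type $(3,1)$, write $N=x_0\partial_1+x_1\partial_2$ and $v=x_1^2-2x_0x_2$. We have $\ell\in\spn{x_0,x_3}$, and $\ell^3=N(h)$ lies in the ideal $(x_0,x_1)$. So $\ell$ is a multiple of $x_0$. The kernel of $N$ is $\CC[x_0,x_3,v]$, and hence $\alpha=\omega(x_0,C)$ with $C$ in the six-dimensional space
\[
\spn{x_0^2x_1,\ x_3v,\ x_3^3,\ x_0v,\ x_0^2x_3,\ x_0x_3^2}.
\]
The substitutions $x_3\mapsto x_3+c_1x_0$ and $x_2\mapsto x_2+c_2x_0+c_3x_3$ commute with $N$. When the coefficient of $x_3v$ is nonzero, they remove the last three terms, up to a multiple of $x_0^3$ that does not affect $\alpha$. So the pair lies in $\sC_7$.
\end{proof}

Propositions~\ref{prop:ranktwo}, \ref{prop:ss} and~\ref{prop:nilp} together show that $\PB=\cK$.

\section{Separation of the components}\label{sec:separate}

For a pair $(\alpha,Z)$, let $P=i_Z\alpha$ and let $\fc\subset\g$ be the stabilizer of the pair. Let $\ft$ be the vector space of the fields $Z$ in a given row. On the normal forms of that row we have $\ft\subset\fc$.

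The quartic $P$ vanishes on the second through sixth rows. For a general normal form in the other rows, it factors as follows.
\begin{center}
\begin{tabular}{c|l}
$\sT$, $\sC_7$ & four linear forms\\
$\sL_1$, $\sL_2$ & $x_0x_1$ times an irreducible quadric\\
$\sQ$ & two irreducible quadrics\\
$\sC_1,\dots,\sC_6$ & $x_0$ times the irreducible cubic $C$
\end{tabular}
\end{center}
In $\sC_2,\dots,\sC_6$, the cubic is irreducible because it is linear in one of the variables, with coprime coefficients.

\begin{lemma}\label{lem:c7}
A general normal form in the row $\sC_7$ has $\fc=\ft$.
\end{lemma}

\begin{proof}
Let $N$ and $v$ be as at the end of the last proof, and let $C=ax_0^2x_1+bx_3v+cx_3^3$ with $ab\neq0$. Modulo $E$, a field commuting with $N$ has the form
\[
Y=e_0x_3\partial_3+e_1N+e_2x_0\partial_2+e_3x_0\partial_3+e_4x_3\partial_2 .
\]
Its traceless part preserves $\alpha$ exactly when $Y(C)\equiv e_0C$ modulo $x_0^3$. We compute
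\[
Y(C)\equiv(e_0x_3+e_3x_0)(bv+3cx_3^2)-2bx_0x_3(e_2x_0+e_4x_3).
\]
The coefficients of $x_0^2x_1$, $x_0x_1^2$, $x_0x_3^2$ and $x_0^2x_3$ give in turn $e_0=e_3=e_4=e_2=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
It remains to show that none of the sixteen cones is contained in another.

The first six dominate different components of Theorem~\ref{thm:cln}. Each of the last ten lies over the component $\sL(1,1,2)$, $\sR(2,2)$ or $\sR(1,3)$ of that theorem, and has smaller dimension than the row of the same name. So none of the first six is contained in another row.

The last ten rows are pairwise different. The eigenvalues of $Z$ distinguish all of them except $\sQ$, $\sC_4$ and $\sC_5$, where the eigenvalues are $\pm t,\pm3t$. In $\sQ$ the quartic $P$ has no linear factor. In $\sC_4$ and $\sC_5$, its linear factor has an eigenvalue of the larger and the smaller absolute value, respectively.

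A strict inclusion of one of these ten in another row requires that row to have larger dimension and $P\neq0$. It can therefore only be $\sT$, $\sL_1$, $\sL_2$ or $\sC_1$. We exclude these by closed conditions.
\begin{itemize}
\item On $\sC_1$, the field $Z$ has an eigenspace of dimension at least three. This fails on the other nine rows.
\item On $\sT$, $\sL_1$ and $\sL_2$, we have $\dim\fc\ge2$. This fails on $\sC_7$ by Lemma~\ref{lem:c7}.
\item On $\sT$, the quartic $P$ is a product of linear forms. This fails on $\sL_1$, $\sL_2$, $\sQ$ and $\sC_1,\dots,\sC_6$.
\item On $\sL_1$ and $\sL_2$, the quartic $P$ is divisible by a product of two linear forms. This fails on $\sQ$ and $\sC_1,\dots,\sC_6$.
\end{itemize}
Since $\sL_1$ and $\sL_2$ have the same dimension, no inclusion is left.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $K_1,\dots,K_{16}$ for the components of $\PB$, and $\ft_i$ for the corresponding spaces $\ft$. By Theorem~\ref{thm:kont}, the germ $\QDef$ has exactly sixteen branches $B_i$, and $B_i$ has tangent cone $K_i$.

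Let $F_i\subset\QA$ be the Zariski closure of the orbit of the $i$th family of Section~\ref{sec:families}. It is irreducible, and one of its branches at the origin has a tangent cone containing $K_i$. That branch lies in some $B_j$. Then $K_i\subset K_j$, so $j=i$, and the branch equals $B_i$ for reasons of dimension. The Zariski closure of a branch of $\QA$ is an irreducible component. Hence $F_i$ is the component containing $B_i$, and $\dim F_i=\dim K_i$. The theorem will follow once we show that the $F_i$ are distinct.

The rows $\sS(2,3)$ and $\sE(3)$ are singled out by their dimensions. We claim that in every other row, a general normal form $(\alpha,Z)$ has $\fc=\ft_i$. By Lemma~\ref{lem:c7} we may assume that $Z$ is diagonal. The pair lies on no other component, so $\{\alpha\}\times\fc\subset K_i$. It is also an interior point of the orbit of the normal forms in $K_i$, so every $Z'\in\fc$ near $Z$ is conjugate to an element of $\ft_i$. Thus $Z'$ is semisimple, commutes with $Z$, and has no more distinct eigenvalues than $Z$. It must be scalar on each eigenspace of $Z$, and hence diagonal. So $\fc$ lies in one of the finitely many images of $\ft_i$ under permutations of the basis. As $\fc\supset\ft_i$, the claim follows.

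Let $\Gamma_i$ be the set of quadratic bivectors annihilated by some limit of conjugates of $\ft_i$, the limit being taken in the Grassmannian of $\g$. It is a closed $\GL(V)$-stable cone. The relations of the $i$th family are preserved by $\ft_i$, so in our equivariant chart $F_i\subset\Gamma_i$.

Suppose that $F_i=F_j$. Then the tangent cone $K_j$ lies in $\Gamma_i$, so by the claim $\ft_j$ contains a limit of conjugates of $\ft_i$. The same holds with $i$ and $j$ exchanged. The orbits of $\ft_i$ and $\ft_j$ therefore have the same closure, and the two spaces are conjugate. This forces $i=j$, unless both rows are among $\sQ$, $\sC_4$ and $\sC_5$.

In that case, if $i\neq j$, we may assume that row $i$ is $\sC_4$ or $\sC_5$. Its algebras are twists by diagonal maps $g$ of algebras in which $x_0$ is central. They have the relations $x_0\otimes g^{-1}y-y\otimes g^{-1}x_0$ for $y\in V$, so in the chart they satisfy $\pi(x_0,V)\subset x_0V$. Repeat the argument using limits $(\CC\ell,\ft')$ of conjugates of $(\CC x_0,\ft_i)$, and requiring also that $\pi(\ell,V)\subset\ell V$. A general normal form in row $j$ then admits such an $\ell$, with $\ft'=\ft_j$. This $\ell$ divides the Pfaffian $P$, and its eigenvalue has the larger or smaller absolute value according as row $i$ is $\sC_4$ or $\sC_5$. As in the previous proof, this identifies row $j$ with row $i$, a contradiction.
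\end{proof}

\end{document}
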